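\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\sfF}{\mathsf{F}}
\newcommand{\sfJ}{\mathsf{J}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfL}{\mathsf{L}}
\newcommand{\sfh}{\mathsf{h}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Dir}{\mathrm{Dir}}
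\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\EVI}{\mathrm{EVI}}

\begin{document}

\title{Incompressible flows of least action are unique\\ when their endpoints have finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Brenier's least action principle for incompressible fluids, one prescribes the joint law $\gamma$ of the initial and final positions of the particles. The pressure gradient is known to be unique, but the optimal flow need not be.
We prove that the flow is unique whenever $\gamma$ has finite entropy, and that each trajectory is then a function of its two endpoints. No smallness of the data and no regularity of the pressure are required.
For arbitrary $\gamma$, we show that the restriction of an optimal flow to any shorter time interval is the only optimal flow between its own endpoints.
We deduce that Arnold's shortest path problem, posed in the space of measure-preserving maps, has exactly one solution for a Baire-generic final configuration.
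The results hold in every dimension, on convex bodies and on closed Riemannian manifolds.
\end{abstract}

\vspace{.5cm}

\textbf{MSC [2020] Primary 49Q22, 35Q31 Secondary 58E10, 76M30}

\section{Introduction}

Let $p=p(t,x)$ be a smooth potential on the flat torus, and call a path $\omega$ \emph{minimal} if it minimizes $\int_0^1\big(\frac12|\dot\omega_t|^2-p(t,\omega_t)\big)\rd t$ among the paths with the same endpoints.
Two distinct minimal paths issued from one point cannot meet at a time $t\in(0,1)$, since switching from one to the other would produce a minimal path with a corner.
Moreover, Lebesgue-almost every pair of points is joined by a single minimal path, because the minimal value is a Lipschitz function of the endpoints whose differential prescribes the initial velocity.
The particles of an incompressible fluid of least action follow minimal paths for the pressure. If the pressure were smooth, the motion would thus be determined by the joint law of the endpoints, as soon as this law is absolutely continuous.

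The least action principle goes back to Arnold \cite{Arn66}, who interpreted the Euler equations in a domain $D$ as the geodesic equation on the group of volume-preserving diffeomorphisms.
Shortest paths from the identity exist for final configurations that are close to it in a strong norm \cite{EM70}, but Shnirelman \cite{Shn85} showed that they may fail to exist in general.
Brenier \cite{Bre89} restored existence by allowing \emph{generalized flows}, namely probability measures $\eta$ on paths, and by solving
\begin{equation}
\label{eq:LA}
\min\left\{\int\!\!\int_0^1\frac12|\dot\omega_t|^2\,\rd t\,\rd\eta(\omega)\ :\
\omega_t\sim m\ \text{ for all }t,\quad (\omega_0,\omega_1)\sim\gamma\right\}.
\end{equation}
Here $m$ is the normalized volume of $D$, the datum $\gamma$ is a probability measure on $D\times D$ with both marginals equal to $m$, and $\sim$ specifies a law under $\eta$.

The gradient of the pressure associated with \eqref{eq:LA} is unique \cite{Bre93}. The flow is not: a disc can be turned by the angle $\pi$ in either direction, or by a third motion in which every particle splits \cite{Bre89}, and Bernot, Figalli and Santambrogio \cite{BFS09} found a large family of further solutions with the same data.
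On the positive side, a smooth solution of the Euler equations in a convex domain is the only minimizer on time intervals that are short in terms of the Hessian of its pressure \cite{Bre89}, and uniqueness holds for some explicit one-dimensional data \cite{Bre89,BFS09}.
We are not aware of any earlier uniqueness theorem for large data of a general kind.
The obstacle is the roughness of the pressure. Ambrosio and Figalli, improving on \cite{Bre99}, proved on the torus that $p\in L^2_{\rm loc}((0,1);BV)$ and that optimal flows are concentrated on suitably defined minimal paths \cite{AF08,AF09}. The force $-\nabla p$ is then merely a measure, and the argument above, which rests on uniqueness for the equation $\ddot\omega=-\nabla p$, breaks down.
Uniqueness has instead been obtained by changing the problem: if $\gamma$ has finite entropy, the entropic regularization of \eqref{eq:LA} introduced in \cite{ACLZ20} has a unique solution, by strict convexity. See \cite{BM20} for its relation with \eqref{eq:LA} and \cite{CP26} for a recent discussion.

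\textbf{We prove here that the unregularized problem \eqref{eq:LA} has a unique solution for every $\gamma$ of finite entropy, and that this solution assigns a single trajectory to almost every pair of endpoints.}
This is an incompressible counterpart of Brenier's theorem \cite{Bre91} on the uniqueness and the Monge structure of optimal transport plans.
The first of the two facts recalled above survives with no assumption at all on $\gamma$: under any optimal flow, the whole trajectory is a function of $(\omega_0,\omega_t)$, for each $t\in(0,1)$. Hence uniqueness can only fail at the very last time up to which a flow is optimal, as happens for geodesics on a Riemannian manifold.
Finally, we return to Arnold's problem and solve it, without splitting of particles, for a generic measure-preserving map. This is a statement in the spirit of Ekeland's infinite-dimensional Hopf--Rinow theorem \cite{Eke78}.

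Our strategy comes from the work of Lavenant, Monsaingeon, Tamanini and Vorotnikov \cite{LMTV21} on harmonic maps with values in metric spaces. They let a minimizer follow a gradient flow for a duration that depends on the point of the domain, and extract information from the defect of optimality of the resulting competitor.
With the heat flow, this perturbation was first applied to \eqref{eq:LA} by Baradat and Monsaingeon \cite{BM20}, who deduced the convexity in time of the entropy; see also \cite{Lav17,MTV23}.
We use the defect of optimality for a different purpose. We paint the trajectories of an optimal flow in two colours and blur each colour by the heat flow. Where the blurred colours overlap, merging them saves kinetic energy, and the saving cannot exceed the cost of the blurring. This forces the information that the position carries about the colour to be constant in time. The pressure plays no role in the argument.
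The conservation of information is akin to the renormalization property of DiPerna and Lions \cite{DL89}. To carry it up to the final time we use that a merging of two colours would make the entropy jump, an idea due to Rajala and Sturm \cite{RS14} in the context of optimal transport on metric measure spaces.

\begin{rmk}[Other models]
Incompressibility enters only through the fact that the heat flow preserves it. The proof therefore also gives uniqueness in Brenier's multiphase model \cite{Bre97}, and uniqueness of the optimal measure on trajectories in first-order mean field planning problems with a local, spatially homogeneous congestion cost, cf.\ \cite{OPS19}. See Theorem~\ref{th:general} and Remark~\ref{rk:models}.
\end{rmk}

Section~\ref{s2} describes the framework and states the results. Section~\ref{s3} gathers the estimates on the heat flow that we need, including the mixing inequality of Lemma~\ref{lem:mixing}. The theorems are proved in Section~\ref{s4}, and two auxiliary lemmas are deferred to Appendix~\ref{ap}.

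\section{Main statements}
\label{s2}

\subsection*{Setting}

Throughout, $D$ is either a compact convex subset of $\R^d$ with non-empty interior, or a compact connected smooth Riemannian manifold of dimension $d$ without boundary, such as the flat torus $\T^d$. Its distance is $\sfd$ and its normalized volume is $m$. We fix $\kappa\geq0$ such that the Ricci curvature is at least $-\kappa$, with $\kappa=0$ in the convex case.

The set $\cP(D)$ of probability measures on $D$ carries the quadratic Wasserstein distance $W$. The relative entropy of two probability measures is $H(\mu|\nu)=\int\log\frac{\rd\mu}{\rd\nu}\,\rd\mu$ if $\mu\ll\nu$, and $+\infty$ otherwise. We write $\Ent(\mu)=H(\mu|m)\in[0,+\infty]$, and we use the same letter for an absolutely continuous measure and for its density.

The Dirichlet energy of a continuous curve $c$ in a metric space $({\rm X},\sfd_{\rm X})$ is
\begin{equation}
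\label{eq:Dir}
\Dir(c;[t',t'']):=\sup_{t'=t_0<\dots<t_n=t''}\ \sum_{j=0}^{n-1}\frac{\sfd_{\rm X}^2(c_{t_j},c_{t_{j+1}})}{2(t_{j+1}-t_j)},
\qquad \Dir(c):=\Dir(c;[0,1]).
\end{equation}
The supremum is the limit along dyadic partitions. It equals $\frac12\int|\dot c_t|^2\rd t$ if $c$ is absolutely continuous with metric speed $|\dot c_t|$, and $+\infty$ otherwise. We use this notation for curves both in $D$ and in $\cP(D)$.

Let $\cC=C([0,1],D)$, and let $\Gamma(D)$ be the set of probability measures on $D\times D$ whose two marginals are $m$. It is compact for the narrow topology.

\begin{defi}
A measure $\eta\in\cP(\cC)$ is an \emph{incompressible flow with endpoints} $\gamma\in\Gamma(D)$ if, under $\eta$, the law of $\omega_t$ is $m$ for every $t$ and the law of $(\omega_0,\omega_1)$ is $\gamma$. It is an \emph{optimal flow} if it minimizes the action
\[
\cA(\eta):=\int\Dir(\omega)\,\rd\eta
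\]
among the incompressible flows with the same endpoints. Flows on other time intervals are defined in the same way.
\end{defi}

For every $\gamma\in\Gamma(D)$ there is an optimal flow, and its action is finite; see Lemma~\ref{lem:value}.
Given a random variable $Z$, we say that $\omega$ is \emph{determined by $Z$} under $\eta$ if $\omega=\Phi(Z)$ holds $\eta$-almost surely for some Borel map $\Phi$.

\subsection*{The main results}

We begin with the uniqueness theorem.

\begin{theo}[Uniqueness]
\label{th:unique}
Let $\gamma\in\Gamma(D)$ satisfy $H(\gamma|m\otimes m)<\infty$. Then there is exactly one optimal flow $\eta$ with endpoints $\gamma$. Moreover $\omega$ is determined by $(\omega_0,\omega_1)$ under $\eta$.
\end{theo}

The next result applies to all data, and in particular to the deterministic ones $\gamma_h:=({\rm id},h)_\#m$, where $h:D\to D$ preserves $m$.

\begin{theo}[Uniqueness on subintervals]
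\label{th:sub}
Let $\eta$ be an optimal flow with arbitrary endpoints, and let $0\leq t_1<t_2\leq1$ with $(t_1,t_2)\neq(0,1)$. Then the whole path $\omega$ is determined by $(\omega_{t_1},\omega_{t_2})$ under $\eta$, and the restriction of $\eta$ to $[t_1,t_2]$ is the only optimal flow on $[t_1,t_2]$ with its endpoints.
\end{theo}

Let $S(D)$ be the set of Borel maps $h:D\to D$ with $h_\#m=m$, up to equality almost everywhere. It is a complete metric space for the distance $\big(\int\sfd^2(h,h')\rd m\big)^{1/2}$. When $D$ is a cube of dimension $d\geq2$, it is the closure of the group of volume-preserving diffeomorphisms \cite{BG03}.
By a \emph{path in $S(D)$} we mean a Borel map $g:D\to\cC$ such that $g_t\in S(D)$ for every $t$. Its action is $\int\Dir(g(x))\,\rd m(x)$.

\begin{theo}[Generic solvability of the shortest path problem]
\label{th:generic}
There is a dense $G_\delta$ subset of $S(D)$ such that, for each $h$ in this subset, exactly one path $g$ in $S(D)$ (up to $m$-null sets) minimizes the action under the conditions $g_0={\rm id}$ and $g_1=h$. Furthermore, $g_\#m$ is the only optimal flow with endpoints $\gamma_h$.
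\end{theo}

All three theorems derive from a statement about flows of labelled particles. Let $\sfL$ be a Polish space of labels, and let $(\sfS_s)_{s\geq0}$ be the heat semigroup on $\cP(D)$, with Neumann conditions if $D$ has a boundary. Let $\sfF:\cP(D)\to[0,+\infty]$ be lower semicontinuous, convex for the linear structure, and such that
\begin{equation}
\label{eq:F}
\sfF(\sfS_s\mu)\leq\sfF(\mu)\qquad\text{for all }s\geq0,\ \mu\in\cP(D).
\end{equation}
For $\eta\in\cP(\sfL\times\cC)$, with generic point $(a,\omega)$, we write $\bar\rho_t$ for the law of $\omega_t$, $P$ for the law of $a$, and $\rho^a_t$ for the conditional law of $\omega_t$ given $a$. We call $\eta$ an \emph{optimal plan} if its cost
\[
\cA(\eta)+\int_0^1\sfF(\bar\rho_t)\,\rd t
\]
is finite, and minimal among the measures that give the same law to $(a,\omega_0)$ and the same law to $(a,\omega_1)$.

\begin{theo}[Labelled particles]
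\label{th:general}
Let $\eta$ be an optimal plan.
\begin{enumerate}[label={\rm(\roman*)}]
\item For every $t\in(0,1)$, $\omega$ is determined by $(a,\omega_t)$ under $\eta$.
\item If $\int\Ent(\rho_1^a)\,\rd P(a)<\infty$, then $\omega$ is also determined by $(a,\omega_1)$, and $\eta$ is the only optimal plan with its laws of $(a,\omega_0)$ and $(a,\omega_1)$.
\end{enumerate}
\end{theo}

\begin{rmk}
\label{rk:models}
The multiphase model corresponds to $\sfF(m)=0$ and $\sfF=+\infty$ elsewhere. The planning problem corresponds to a single label and to $\sfF(\mu)=\int F(\mu)\,\rd m$, with $F\geq0$ convex, lower semicontinuous and superlinear; then \eqref{eq:F} is Jensen's inequality. After reversing time, Theorem~\ref{th:general} says in this case that the trajectory of an agent is a function of its starting point, provided the initial distribution has finite entropy.
\end{rmk}

\begin{rmk}
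Some assumption on $\gamma$ is needed in Theorem~\ref{th:unique}, and concentration on a hypersurface of $D\times D$ is enough to destroy uniqueness. On $\T^d=\R^d/\mathbb Z^d$, let $x$ be uniform and let $v$ be independent of $x$ and uniform in $(-\frac12,\frac12)^{d-1}$. The two flows $\omega^\pm_t=x+t(\pm\frac12,v)$ are incompressible and have the same endpoints. Both are optimal, because every particle follows a shortest geodesic. The same example shows that $(t_1,t_2)=(0,1)$ must be excluded in Theorem~\ref{th:sub}.
\end{rmk}

\begin{rmk}
We do not know whether Theorem~\ref{th:unique} holds for absolutely continuous $\gamma$ of infinite entropy. In Theorem~\ref{th:generic}, genericity refers to the $L^2$ topology, so the theorem gives no information on a given smooth $h$. Nor do we claim that the maps $g_t$ are invertible.
\end{rmk}

\section{Some useful properties of the heat flow and of mixtures}
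\label{s3}

\subsection*{Properties of the heat flow}

The space $(D,\sfd,m)$ satisfies the Riemannian curvature-dimension condition with curvature $-\kappa$ and dimension $d$. We use the following known facts, for which we refer to \cite{AGS08,AGS14,Erb10,EKS15}.

\begin{enumerate}[label={(\roman*)}]
\item \emph{Kernel.} For $s>0$ the measure $\sfS_s\mu$ has density $\int k_s(\cdot,y)\,\rd\mu(y)$, where $k$ is positive, symmetric in the space variables, and locally Lipschitz on $(0,\infty)\times D\times D$. One has $\sfS_sm=m$, and $(s,\mu)\mapsto\sfS_s\mu$ is continuous on $[0,\infty)\times\cP(D)$.

\item \emph{Evolution variational inequality.} The curve $s\mapsto\sfS_s\mu$ is locally absolutely continuous on $(0,\infty)$, and for every $\nu$ of finite entropy
\begin{equation}
\label{eq:EVI}
\tag{$\EVI$}
\frac12\frac{\rd}{\rd s}W^2(\sfS_s\mu,\nu)-\frac\kappa2W^2(\sfS_s\mu,\nu)\leq\Ent(\nu)-\Ent(\sfS_s\mu)\qquad\text{for a.e. }s>0.
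\end{equation}
Moreover $W(\sfS_s\mu,\sfS_s\nu)\leq e^{\kappa s}W(\mu,\nu)$ for all $\mu,\nu$.

\item \emph{Dissipation.} As $s\downarrow0$, $\Ent(\sfS_s\mu)$ increases to $\Ent(\mu)$. With the Fisher information $I(\mu):=\int|\nabla\log\mu|^2\rd\mu$, one has
\begin{equation}
\label{eq:dissipation}
\Ent(\sfS_{s_1}\mu)-\Ent(\sfS_{s_2}\mu)=\int_{s_1}^{s_2}I(\sfS_s\mu)\,\rd s,\qquad 0<s_1<s_2.
\end{equation}

\item \emph{Dimensional contraction} \cite{EKS15}. For all $\mu_1,\mu_2\in\cP(D)$ and $s_1,s_2\in[0,\eps]$,
\begin{equation}
\label{eq:EKS}
W^2(\sfS_{s_1}\mu_1,\sfS_{s_2}\mu_2)\leq e^{2\kappa\eps}\Big(W^2(\mu_1,\mu_2)+2d\,(\sqrt{s_1}-\sqrt{s_2})^2\Big).
\end{equation}
\end{enumerate}

On the torus, \eqref{eq:EKS} follows by adding $\sqrt{2s_1}\,\xi$ and $\sqrt{2s_2}\,\xi$, for one independent standard Gaussian vector $\xi$, to the two components of an optimal coupling.

Inserting \eqref{eq:EKS} in \eqref{eq:Dir} gives a first bound on the cost of running the heat flow for a variable duration. If $\rho$ is a continuous curve in $\cP(D)$, if $0\leq\phi\leq\eps$, and if $\sqrt\phi$ is $\ell$-Lipschitz on $[t',t'']$, then the curve $\sfS_\phi\rho:t\mapsto\sfS_{\phi(t)}\rho_t$ satisfies
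\begin{equation}
\label{eq:cost_quadratic}
\Dir(\sfS_\phi\rho;[t',t''])\leq e^{2\kappa\eps}\Big(\Dir(\rho;[t',t''])+d\,\ell^2(t''-t')\Big).
\end{equation}
No entropy appears here, so \eqref{eq:cost_quadratic} applies to curves that start from a Dirac mass. In exchange, $\phi$ has to vanish quadratically. Linear vanishing is handled by the two-point estimate of \cite{MTV23} and \cite[Lemma 3.1]{LMTV21}, whose short proof we include in the following lemma.

\begin{lem}
\label{lem:linear}
Let $\rho:[\tau,1]\to\cP(D)$ be continuous with $\Ent(\rho_1)<\infty$. Let $\lambda>0$, $\phi(t)=\lambda(1-t)$ and $\eps=\phi(\tau)$. Then
\begin{equation}
\label{eq:cost_linear}
\Dir(\sfS_\phi\rho;[\tau,1])+\lambda\big(\Ent(\sfS_\eps\rho_\tau)-\Ent(\rho_1)\big)\leq e^{2\kappa\eps}\,\Dir(\rho;[\tau,1]).
\end{equation}
\end{lem}

\begin{proof}
Let $0\leq s_1<s_2\leq\eps$ and $\nu_i=\sfS_{s_i}\mu_i$, with $\Ent(\nu_1)<\infty$. By \eqref{eq:EVI} and the monotonicity of the entropy, for a.e.\ $s\in(s_1,s_2)$,
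\[
\frac12\frac{\rd}{\rd s}\Big(e^{-\kappa s}W^2(\sfS_s\mu_2,\nu_1)\Big)\leq e^{-\kappa s}\big(\Ent(\nu_1)-\Ent(\nu_2)\big).
\]
We integrate, multiply by $e^{\kappa s_2}$, and use $W(\sfS_{s_1}\mu_2,\nu_1)\leq e^{\kappa s_1}W(\mu_2,\mu_1)$. With $\theta(r):=\int_0^re^{\kappa s}\rd s$, this gives
\begin{equation}
\label{eq:two_point}
\frac12W^2(\nu_1,\nu_2)+\theta(s_2-s_1)\big(\Ent(\nu_2)-\Ent(\nu_1)\big)\leq\frac{e^{2\kappa\eps}}2W^2(\mu_1,\mu_2).
\end{equation}
Now take a dyadic partition $(t_j)$ of $[\tau,1]$ with step $\delta$, and apply \eqref{eq:two_point} to $(s_2,\mu_2)=(\phi(t_j),\rho_{t_j})$ and $(s_1,\mu_1)=(\phi(t_{j+1}),\rho_{t_{j+1}})$. Divide by $\delta$ and sum over $j$. The entropies telescope, with the common coefficient $\theta(\lambda\delta)/\delta$, which tends to $\lambda$ as $\delta\to0$.
\end{proof}

\subsection*{Mixtures}

Fix weights $\alpha_0,\alpha_1\geq0$ with sum $1$. In all sums over $i\in\{0,1\}$, a term with $\alpha_i=0$ is omitted. For $\mu^0,\mu^1\in\cP(D)$ with mixture $\mu=\sum_i\alpha_i\mu^i$, define
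\[
\sfJ(\mu^0,\mu^1):=\sum_i\alpha_iH(\mu^i|\mu).
\]
This is the mutual information between a colour $i$, drawn with probability $\alpha_i$, and a point drawn from $\mu^i$. Let $\sfh(r)=-r\log r-(1-r)\log(1-r)$, which is non-negative on $[0,1]$ and vanishes only at $0$ and $1$. Expanding the logarithms gives
\begin{gather}
\label{eq:J_h}
\sfJ(\mu^0,\mu^1)=\sfh(\alpha_1)-\int\sfh\Big(\frac{\rd(\alpha_1\mu^1)}{\rd\mu}\Big)\rd\mu\ \in[0,\log2],\\
\label{eq:J_Ent}
\sum_i\alpha_i\Ent(\mu^i)=\Ent(\mu)+\sfJ(\mu^0,\mu^1)\quad\text{in }[0,+\infty].
\end{gather}
Relative entropy is jointly lower semicontinuous, and it does not increase when the same Markov kernel is applied to both of its arguments. Hence
\begin{equation}
\label{eq:J_limit}
\lim_{s\downarrow0}\sfJ(\sfS_s\mu^0,\sfS_s\mu^1)=\sfJ(\mu^0,\mu^1).
\end{equation}
If $\mu^0,\mu^1$ have positive Lipschitz densities, then $\nabla\log\mu$ is the average of the $\nabla\log\mu^i$ with weights $\alpha_i\mu^i/\mu$, and we set
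\[
\sfK(\mu^0,\mu^1):=\sum_i\alpha_iI(\mu^i)-I(\mu)=\sum_i\alpha_i\int|\nabla\log\mu^i-\nabla\log\mu|^2\,\rd\mu^i.
\]
By \eqref{eq:dissipation} and \eqref{eq:J_Ent}, $\sfK$ is the rate at which $\sfJ$ decreases along the heat flow. Since $\sfJ$ takes values in $[0,\log2]$, we have for arbitrary $\mu^0,\mu^1\in\cP(D)$
\begin{equation}
\label{eq:K_integral}
\int_0^\infty\sfK(\sfS_s\mu^0,\sfS_s\mu^1)\,\rd s\leq\log2.
\end{equation}

We also recall the Eulerian description of the energy, see \cite[Theorem 8.3.1]{AGS08} and \cite{Erb10}. A \emph{velocity field} for a continuous curve $\mu$ in $\cP(D)$ is a Borel vector field $w_t(x)$ with $\int_0^1\!\int|w_t|^2\rd\mu_t\rd t<\infty$ such that
\begin{equation}
\label{eq:CE}
\frac{\rd}{\rd t}\int\zeta\,\rd\mu_t=\int\nabla\zeta\cdot w_t\,\rd\mu_t\qquad\text{in }\mathcal D'(0,1),\text{ for all }\zeta\in C^1(D).
\end{equation}
Every velocity field satisfies $2\Dir(\mu)\leq\int_0^1\!\int|w_t|^2\rd\mu_t\rd t$, and if $\Dir(\mu)<\infty$ there is one that achieves equality.

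The next lemma says that the information can change along a pair of curves only if mixing them saves energy.

\begin{lem}[Mixing inequality]
\label{lem:mixing}
Let $\rho^0,\rho^1$ be curves of finite energy in $\cP(D)$. Let $\phi:[0,1]\to[0,\infty)$ be positive on $(0,1)$, with $\sqrt\phi$ Lipschitz. Set $\mu^i=\sfS_\phi\rho^i$, $\mu=\sum_i\alpha_i\mu^i$ and
\[
G:=\sum_i\alpha_i\Dir(\mu^i)-\Dir(\mu).
\]
Then $G\geq0$ and, for $0<t_1<t_2<1$,
\begin{equation}
\label{eq:mixing}
\big|\sfJ(\mu^0_{t_2},\mu^1_{t_2})-\sfJ(\mu^0_{t_1},\mu^1_{t_1})\big|^2\leq2G\int_{t_1}^{t_2}\sfK(\mu^0_t,\mu^1_t)\,\rd t.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:cost_quadratic} the curves $\mu^i$ have finite energy. Let $w^i$ be velocity fields that realize it. For $t\in(0,1)$, let $w_t$ be the average of the $w_t^i$ with weights $\alpha_i\mu^i_t/\mu_t$. Equation \eqref{eq:CE} is linear in $(\mu,w\mu)$, so $w$ is a velocity field for $\mu$. Therefore
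\begin{equation}
\label{eq:variance}
\int_0^1\sum_i\alpha_i\int|w^i_t-w_t|^2\rd\mu^i_t\,\rd t
=2\sum_i\alpha_i\Dir(\mu^i)-\int_0^1\!\!\int|w_t|^2\rd\mu_t\,\rd t\leq2G.
\end{equation}
The chain rule of Lemma~\ref{lem:chain} applies on $[t_1,t_2]$ to $\mu^0$, to $\mu^1$, and to $\mu=\sfS_\phi(\sum_i\alpha_i\rho^i)$. In view of \eqref{eq:J_Ent}, the function $t\mapsto\sfJ(\mu^0_t,\mu^1_t)$ is absolutely continuous there, with derivative
\begin{multline*}
\sum_i\alpha_i\int\nabla\log\mu^i_t\cdot w^i_t\,\rd\mu^i_t-\int\nabla\log\mu_t\cdot w_t\,\rd\mu_t\\
=\sum_i\alpha_i\int(\nabla\log\mu^i_t-\nabla\log\mu_t)\cdot(w^i_t-w_t)\,\rd\mu^i_t.
\end{multline*}
The equality holds because $\nabla\log\mu_t$ and $w_t$ are averages with the same weights. Integrating in time and using the Cauchy--Schwarz inequality together with \eqref{eq:variance}, we obtain \eqref{eq:mixing}.
\end{proof}

\section{Proof of the main results}
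\label{s4}

Most of this section concerns Theorem~\ref{th:general}. We fix an optimal plan $\eta$ and a Borel set $B\subset\sfL\times\cC$, and we call $i:=\mathbf 1_B(a,\omega)$ the \emph{colour} of a particle. Let $\alpha_0(a),\alpha_1(a)$ be the conditional probabilities of the two colours given $a$, and let $\rho_t^{a,i}$ be the conditional law of $\omega_t$ given $(a,i)$. These laws are taken from disintegrations of $\eta$, so that they are continuous in $t$ and
\[
\rho^a_t=\sum_i\alpha_i(a)\rho_t^{a,i}.
\]
The quantity to be studied is the uncertainty that remains on the colour once the label and the position are known:
\[
U_B(t):=\int\sfh\big(\eta(B\,|\,a,\omega_t)\big)\,\rd\eta.
\]
It vanishes if and only if $B$ belongs to the $\sigma$-algebra generated by $(a,\omega_t)$, up to an $\eta$-null set. By \eqref{eq:J_h}, with the weights $\alpha_i(a)$,
\begin{equation}
\label{eq:U_J}
U_B(t)=\int\sfh(\alpha_1(a))\,\rd P(a)-\int\sfJ(\rho^{a,0}_t,\rho^{a,1}_t)\,\rd P(a).
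\end{equation}

The plan is as follows. We run the heat flow for a duration of order $\lambda$ that vanishes at $t=0$ and $t=1$. This produces a competitor (Lemma~\ref{lem:competitor}) whose action exceeds the minimum by $O(\lambda)$, so the saving $G$ in \eqref{eq:mixing} is $O(\lambda)$ on average. On the other hand, \eqref{eq:K_integral} makes the integral of $\sfK$ of size $o(1/\lambda)$ along a sequence $\lambda\to0$. Hence $U_B$ is constant in $(0,1)$ (Proposition~\ref{prop:constant}). A second perturbation bounds the entropy near $t=1$ (Proposition~\ref{prop:entropy}), and this prevents $U_B$ from jumping up at the final time (Corollary~\ref{cor:endpoint}).

\begin{lem}
\label{lem:competitor}
Let $b$ stand either for $a$ or for $(a,i)$, and let $Q$ be its law. For every continuous $\phi:[0,1]\to[0,\infty)$ with $\phi(0)=\phi(1)=0$,
\begin{equation}
\label{eq:competitor}
\int\Dir(\rho^b)\,\rd Q(b)\leq\cA(\eta)\leq\int\Dir(\sfS_\phi\rho^b)\,\rd Q(b).
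\end{equation}
\end{lem}

\begin{proof}
The conditional law of $(\omega_t,\omega_{t'})$ given $b$ is a coupling of $\rho^b_t$ and $\rho^b_{t'}$. By \eqref{eq:Dir}, $\Dir(\rho^b)$ is thus at most the conditional expectation of $\Dir(\omega)$ given $b$. This proves the first inequality.

For the second one, assume that its right-hand side is finite. By the superposition principle \cite{Lis07}, every curve $\mu$ of finite energy in $\cP(D)$ is the curve of time marginals of some $\chi\in\cP(\cC)$ with $\cA(\chi)=\Dir(\mu)$. The set of such pairs $(\mu,\chi)$ is Borel. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec95} therefore allows us to choose such a measure $\chi^b$ for $\mu=\sfS_\phi\rho^b$ in a $Q$-measurable way.

Draw $b$ from $Q$, then $\omega$ from $\chi^b$, and let $\eta'$ be the law of $(a,\omega)$. Since $\phi(0)=\phi(1)=0$, the laws of $(a,\omega_0)$ and of $(a,\omega_1)$ are the same under $\eta'$ as under $\eta$. Since the heat flow is linear and $\phi$ does not depend on $b$, the law of $\omega_t$ under $\eta'$ is $\sfS_{\phi(t)}\bar\rho_t$. By \eqref{eq:F}, the second term of the cost, which is finite for $\eta$, is not larger for $\eta'$. The optimality of $\eta$ then gives $\cA(\eta)\leq\cA(\eta')$.
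\end{proof}

\begin{prop}
\label{prop:constant}
The function $U_B$ is constant on $(0,1)$.
\end{prop}

\begin{proof}
Fix $0<t_1<t_2<1$ and let $\psi(t)=\min\{t,1-t\}^2$. For $\lambda\in(0,1]$ we use the duration $\phi=\lambda\psi$, which is bounded by $\lambda$ and whose square root is $\sqrt\lambda$-Lipschitz. By Lemma~\ref{lem:competitor}, for $P$-a.e.\ $a$ the curves $\rho^{a,i}$ of positive weight have finite energy. Set
\[
G_\lambda(a):=\sum_i\alpha_i(a)\Dir(\sfS_{\lambda\psi}\rho^{a,i})-\Dir(\sfS_{\lambda\psi}\rho^a).
\]
We bound the first term from above by \eqref{eq:cost_quadratic} and by the first inequality in \eqref{eq:competitor} with $b=(a,i)$. We bound the second term from below by the second inequality in \eqref{eq:competitor} with $b=a$. This yields
\begin{equation}
\label{eq:defect}
\int G_\lambda\,\rd P\leq e^{2\kappa\lambda}\big(\cA(\eta)+d\lambda\big)-\cA(\eta)\leq C\lambda,
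\end{equation}
where $C$ depends only on $d$, $\kappa$ and $\cA(\eta)$.

Define
\[
J(t,s):=\int\sfJ(\sfS_s\rho^{a,0}_t,\sfS_s\rho^{a,1}_t)\,\rd P(a),\qquad
K(t,s):=\int\sfK(\sfS_s\rho^{a,0}_t,\sfS_s\rho^{a,1}_t)\,\rd P(a),
\]
for $s\geq0$ and $s>0$ respectively. We apply Lemma~\ref{lem:mixing} for each label, take square roots, and integrate in $a$. The Cauchy--Schwarz inequality and \eqref{eq:defect} give
\begin{equation}
\label{eq:J_difference}
\big|J(t_2,\lambda\psi(t_2))-J(t_1,\lambda\psi(t_1))\big|^2\leq2C\lambda R(\lambda),
\qquad R(\lambda):=\int_{t_1}^{t_2}K(t,\lambda\psi(t))\,\rd t.
\end{equation}
By Tonelli's theorem, the change of variable $s=\lambda\psi(t)$ and \eqref{eq:K_integral},
\[
\int_0^1R(\lambda)\,\rd\lambda\leq\log2\int_{t_1}^{t_2}\frac{\rd t}{\psi(t)}<\infty.
\]
As $1/\lambda$ is not integrable at $0$, there is a sequence $\lambda_n\to0$ with $\lambda_nR(\lambda_n)\to0$. By \eqref{eq:J_limit} and dominated convergence, $J(t,s)\to J(t,0)$ as $s\to0$, for each $t$. Passing to the limit in \eqref{eq:J_difference} along $(\lambda_n)$, we find $J(t_2,0)=J(t_1,0)$. By \eqref{eq:U_J}, this means that $U_B(t_2)=U_B(t_1)$.
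\end{proof}

We turn to the final time. Consider the averaged entropies without and with colours,
\[
E(t):=\int\Ent(\rho^a_t)\,\rd P(a),\qquad E_B(t):=\int\sum_i\alpha_i(a)\Ent(\rho^{a,i}_t)\,\rd P(a).
\]
By \eqref{eq:J_Ent} and \eqref{eq:U_J}, they are related for every $t\in[0,1]$ by
\begin{equation}
\label{eq:E_U}
E_B(t)+U_B(t)=E(t)+\int\sfh(\alpha_1(a))\,\rd P(a).
\end{equation}
In particular $E\leq E_B\leq E+\log2$. The next proposition is a one-sided variant of the convexity of the entropy proved in \cite{Lav17,BM20}. It allows $E(0)=+\infty$, which is always the case in the application to \eqref{eq:LA}.

\begin{prop}
\label{prop:entropy}
If $E(1)<\infty$, then for every $\tau\in(0,1)$
\begin{equation}
\label{eq:entropy}
E_B(\tau)\leq E_B(1)+(1-\tau)\Big(\frac d\tau+2\kappa\cA(\eta)\Big).
\end{equation}
\end{prop}

\begin{proof}
For $\lambda>0$, let $\eps=\lambda(1-\tau)$ and
\[
\phi(t):=\begin{cases}\eps\,t^2/\tau^2&\text{if }0\leq t\leq\tau,\\ \lambda(1-t)&\text{if }\tau\leq t\leq1.\end{cases}
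\]
Let $b=(a,i)$, with law $Q$. Since $E_B(1)<\infty$, the measure $\rho^b_1$ has finite entropy for $Q$-a.e.\ $b$. We add \eqref{eq:cost_quadratic} on $[0,\tau]$, where $\ell=\sqrt\eps/\tau$, to \eqref{eq:cost_linear} on $[\tau,1]$, and get
\[
\Dir(\sfS_\phi\rho^b)+\lambda\,\Ent(\sfS_\eps\rho^b_\tau)\leq\lambda\,\Ent(\rho_1^b)+e^{2\kappa\eps}\Big(\Dir(\rho^b)+\frac{d\,\eps}\tau\Big).
\]
Integrating in $b$, using both inequalities in \eqref{eq:competitor}, and dividing by $\lambda$, we arrive at
\[
\int\Ent(\sfS_\eps\rho^b_\tau)\,\rd Q(b)\leq E_B(1)+\frac{e^{2\kappa\eps}-1}\lambda\,\cA(\eta)+e^{2\kappa\eps}\,\frac{d\,(1-\tau)}\tau.
\]
As $\lambda\downarrow0$, the left-hand side tends to $E_B(\tau)$ by monotone convergence, and \eqref{eq:entropy} follows.
\end{proof}

\begin{cor}
\label{cor:endpoint}
If $E(1)<\infty$, then $U_B(1)\leq U_B(t)$ for every $t\in(0,1)$.
\end{cor}

\begin{proof}
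By Proposition~\ref{prop:entropy}, $E_B$ and $E$ are finite on $(0,1]$. By Proposition~\ref{prop:constant} and \eqref{eq:E_U}, for all $t,\tau\in(0,1)$,
\[
U_B(1)-U_B(t)=U_B(1)-U_B(\tau)=\big(E_B(\tau)-E_B(1)\big)+\big(E(1)-E(\tau)\big).
\]
Let $\tau\uparrow1$. The upper limit of the first bracket is non-positive by \eqref{eq:entropy}. So is that of the second one, by the lower semicontinuity of $\Ent$ and Fatou's lemma.
\end{proof}

It remains to choose the colourings.

\begin{proof}[Proof of Theorem~\ref{th:general}]
Consider the countably many sets $B=\{(a,\omega):\omega_r\in O\}$, where $r\in(0,1)$ is rational and $O$ belongs to a countable base of open subsets of $D$. They generate the same $\sigma$-algebra as the random path $\omega$.

For such a set we have $U_B(r)=0$. Given $t\in(0,1)$, Proposition~\ref{prop:constant} shows that $U_B(t)=0$. Thus all these sets belong to the $\sigma$-algebra generated by $(a,\omega_t)$, up to $\eta$-null sets. Since $\cC$ is Polish, $\omega$ coincides almost surely with a Borel function of $(a,\omega_t)$. This proves (i).

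If $E(1)<\infty$, Corollary~\ref{cor:endpoint} gives $U_B(1)=0$ for the same sets, so $\omega$ is determined by $(a,\omega_1)$. Let $\eta'$ be another optimal plan with the same data. The cost is convex, so $\frac12(\eta+\eta')$ is an optimal plan with these data too. By what we have just proved, there is a Borel map $\Phi$ such that $\omega=\Phi(a,\omega_1)$ almost surely under $\frac12(\eta+\eta')$, hence under both $\eta$ and $\eta'$. As $(a,\omega_1)$ has the same law under $\eta$ and $\eta'$, we conclude that $\eta=\eta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:unique}]
Take $\sfL=D$, and let $\sfF(m)=0$ and $\sfF=+\infty$ elsewhere. Condition \eqref{eq:F} holds because $\sfS_sm=m$. Label each particle by its initial position, $a=\omega_0$. This identifies the incompressible flows of finite action and endpoints $\gamma$ with the measures of finite cost under which $(a,\omega_0)\sim({\rm id},{\rm id})_\#m$ and $(a,\omega_1)\sim\gamma$. Indeed, $\bar\rho_t$ is continuous in $t$, so it equals $m$ for every $t$ as soon as it does for almost every $t$. Optimal flows thus correspond to optimal plans. Since
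\[
\int\Ent(\rho^a_1)\,\rd m(a)=H(\gamma|m\otimes m),
\]
the claim follows from Theorem~\ref{th:general}(ii), existence being provided by Lemma~\ref{lem:value}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sub}]
We first recall why restrictions of optimal flows are optimal. Let $[t',t'']\subset[0,1]$, and let $\chi$ be an incompressible flow on $[t',t'']$ under which $(\omega_{t'},\omega_{t''})$ has the same law as under $\eta$. Draw a path from $\eta$, and replace its restriction to $[t',t'']$ by a path drawn from $\chi$ conditionally on having the same positions at times $t'$ and $t''$. The resulting flow $\eta^\chi$ is incompressible and has the same endpoints as $\eta$. Its action differs from $\cA(\eta)$ by the difference between the actions of $\chi$ and of $\eta$ on $[t',t'']$. Hence the restriction of $\eta$ is optimal, and $\eta^\chi$ is optimal whenever $\chi$ is.

Suppose that $t_2<1$. We apply Theorem~\ref{th:general}(i) to the restriction of $\eta$ to $[t_1,1]$, after an affine change of time and with the label $a=\omega_{t_1}$. It shows that $\omega|_{[t_1,1]}$ is determined by $(\omega_{t_1},\omega_{t_2})$. Likewise, if $t_1>0$, reversing time shows that $\omega|_{[0,t_2]}$ is determined by $(\omega_{t_1},\omega_{t_2})$. If $t_1=0$ the first statement covers the whole path, if $t_2=1$ the second one does, and otherwise the two together do. This proves the first claim.

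Now let $\chi$ be an optimal flow on $[t_1,t_2]$ with the same endpoints as the restriction of $\eta$. The first claim applies to the optimal flow $\frac12(\eta+\eta^\chi)$. So a single Borel function of $(\omega_{t_1},\omega_{t_2})$ gives $\omega$ under both $\eta$ and $\eta^\chi$. This pair has the same law under the two flows. Hence $\eta^\chi=\eta$, and $\chi$ is the restriction of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:generic}]
Let $\mathcal O\subset\cP(\cC)$ be the set of all optimal flows, with all possible endpoints. By Lemma~\ref{lem:value} their actions are bounded. As $\Dir$ has compact sublevel sets in $\cC$, the set $\mathcal O$ is tight. It is also closed, because the constraints pass to narrow limits, $\cA$ is lower semicontinuous, and the minimal action is a continuous function of the endpoints. Thus $\mathcal O$ is compact.

Embed $D$ in some $\R^N$, and hence $\cC$ in the Hilbert space $\mathcal H=L^2((0,1),\R^N)$. The function
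\[
\delta(\eta):=\inf_{\Psi\in C(D\times D,\mathcal H)}\int\|\omega-\Psi(\omega_0,\omega_1)\|^2_{\mathcal H}\,\rd\eta
\]
is upper semicontinuous on $\cP(\cC)$, as an infimum of continuous functions. Continuous maps are dense in $L^2(\gamma;\mathcal H)$ for every $\gamma$, so $\delta(\eta)=0$ exactly when $\omega$ is determined by $(\omega_0,\omega_1)$ under $\eta$.

For $n\geq1$, let $N_n\subset\Gamma(D)$ be the set of endpoints of the flows $\eta\in\mathcal O$ with $\delta(\eta)\geq1/n$. It is compact, and by Theorem~\ref{th:unique} it contains no measure of finite entropy. Such measures are dense in $\Gamma(D)$, since $(\sfS_s\otimes\sfS_s)\gamma\in\Gamma(D)$ has a bounded density and tends to $\gamma$ as $s\to0$. Hence $\Gamma(D)\setminus N_n$ is open and dense.

The map $h\mapsto\gamma_h$ is a homeomorphism from $S(D)$ onto its image, see \cite[Lemma 5.4.1]{AGS08}. It is classical that this image is dense in $\Gamma(D)$, cf.\ \cite{BG03}. Indeed, given $\gamma$, cut $D$ into Borel cells $D_j$ of small diameter. Split each $D_j$ into pieces $D_{jk}$, and each $D_k$ into pieces $D'_{jk}$, both of mass $\gamma(D_j\times D_k)$, and let $h$ send $D_{jk}$ to $D'_{jk}$ in a measure-preserving way. Then $\gamma_h$ and $\gamma$ give the same mass to every $D_j\times D_k$.
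It follows that the sets $\{h\in S(D):\gamma_h\notin N_n\}$ are open and dense. By Baire's theorem their intersection is a dense $G_\delta$.

Let $h$ belong to this intersection. Under every optimal flow with endpoints $\gamma_h$, the path is determined by its endpoints. Applying this to the average of two such flows shows that there is only one, say $\eta$, with $\omega=\Phi(\omega_0,\omega_1)$. Then $g(x):=\Phi(x,h(x))$ is a path in $S(D)$ from ${\rm id}$ to $h$, and $g_\#m=\eta$. Any path $g'$ in $S(D)$ from ${\rm id}$ to $h$ induces an incompressible flow $g'_\#m$ with endpoints $\gamma_h$ and with the same action as $g'$. Therefore $g$ is minimizing. If $g'$ is minimizing too, then $g'_\#m=\eta$, and so $g'(x)=\Phi(x,h(x))=g(x)$ for $m$-a.e.\ $x$.
\end{proof}

\appendix

\section{Two technical lemmas}
\label{ap}

The first lemma is the chain rule used in Lemma~\ref{lem:mixing}. The smoothing by the heat kernel allows an elementary proof.

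\begin{lem}
\label{lem:chain}
Let $\rho$ be a curve of finite energy in $\cP(D)$, let $\phi\geq0$ be Lipschitz on $[0,1]$ and positive on $[t_1,t_2]$, and let $w$ be any velocity field for $\mu=\sfS_\phi\rho$. Then $t\mapsto\Ent(\mu_t)$ is absolutely continuous on $[t_1,t_2]$, and for a.e.\ $t$ in this interval
\[
\frac{\rd}{\rd t}\Ent(\mu_t)=\int\nabla\log\mu_t\cdot w_t\,\rd\mu_t.
\]
\end{lem}

\begin{proof}
On $[t_1,t_2]$ the function $\phi$ takes values in a compact subset of $(0,\infty)$. By the properties of the kernel, the densities $\mu_t$ are uniformly Lipschitz, are bounded above and below by positive constants, and satisfy
\[
\|\mu_t-\mu_{t'}\|_{\infty}\leq C\big(W(\rho_t,\rho_{t'})+|t-t'|\big).
\]
So $t\mapsto\mu_t$ is absolutely continuous with values in $L^2(m)$, and in particular differentiable almost everywhere. The function $r\log r$ is smooth on the range of the densities. Hence $\Ent(\mu_t)$ is absolutely continuous, with derivative $\int(1+\log\mu_t)\,\partial_t\mu_t\,\rd m$.

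By \eqref{eq:CE}, for a.e.\ $t$ the identity $\int\zeta\,\partial_t\mu_t\,\rd m=\int\nabla\zeta\cdot w_t\,\rd\mu_t$ holds for all $\zeta$ in a countable dense subset of $C^1(D)$. For a.e.\ $t$ both sides are continuous in $\zeta\in H^1(D)$, so we may take $\zeta=1+\log\mu_t$.
\end{proof}

The second lemma concerns the minimal action $V(\gamma)$ in \eqref{eq:LA}. On the torus, its finiteness is due to Brenier \cite{Bre89}, and Baradat \cite{Bar19} proved that it is even H\"older continuous. We give a short argument that covers all our domains.

\begin{lem}
\label{lem:value}
The function $V$ is bounded and narrowly continuous on $\Gamma(D)$, and the minimum in \eqref{eq:LA} is attained.
\end{lem}

\begin{proof}
The functional $\cA$ has narrowly compact sublevel sets and the constraints are closed. So $V$ is lower semicontinuous, and the minimum is attained whenever it is finite. By linearity of $\cA$ and of the constraints, $V$ is convex. By time reversal, it is invariant under the exchange of the two factors of $D\times D$.

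Write $\gamma=m(\rd x)\gamma_x(\rd y)$. A \emph{connection} from $\gamma$ to $\gamma'$ is a measurable family of curves $\rho^x$ in $\cP(D)$, joining $\gamma_x$ to $\gamma'_x$, such that $\int\rho^x_t\,\rd m(x)=m$ for all $t$. Its energy is $\int\Dir(\rho^x)\,\rd m(x)$. Conditioning on $\omega_0$ and using superposition as in Lemma~\ref{lem:competitor}, we see that $V(\gamma)$ is the least energy of a connection from $\gamma_{\rm id}$ to $\gamma$. Connections can be reversed in time. They can also be concatenated: if the two pieces have energies $e_1,e_2$, optimizing their durations gives energies arbitrarily close to $(\sqrt{e_1}+\sqrt{e_2})^2$.

For $s\in(0,1]$, the curves $t\mapsto\sfS_{st^2}\gamma_x$ form a connection from $\gamma$ to $({\rm Id}\otimes\sfS_s)\gamma$. By \eqref{eq:cost_quadratic}, its energy is at most $de^{2\kappa}s$. Using this once in each variable, we find for $\gamma^s:=(\sfS_s\otimes\sfS_s)\gamma$ that
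\begin{equation}
\label{eq:V_smoothing}
\sqrt{V(\gamma)}\leq\sqrt{V(\gamma^s)}+2e^\kappa\sqrt{ds},\qquad
\sqrt{V(\gamma^s)}\leq\sqrt{V(\gamma)}+2e^\kappa\sqrt{ds}.
\end{equation}

Next, the densities $u_x=\sfS_1\gamma_x$ lie between two positive constants that depend only on $D$. Solve $-\Delta\xi_x=u_x-1$, with Neumann conditions if there is a boundary. The curve $\rho^x_t=(1-t)u_x+t$ admits the velocity field $-\nabla\xi_x/\rho^x_t$, so its energy is bounded in terms of $D$ by the Poincar\'e inequality. These curves form a connection from $({\rm Id}\otimes\sfS_1)\gamma$ to $m\otimes m$. Thus every element of $\Gamma(D)$, including $\gamma_{\rm id}$, is connected to $m\otimes m$ with uniformly bounded energy, and $V$ is bounded.

Finally, let $\gamma_n\to\gamma$ narrowly and fix $s\in(0,1]$. The densities of $\gamma_n^s$ are equi-Lipschitz and converge pointwise, hence uniformly, to that of $\gamma^s$, which is bounded below by a positive constant. We can therefore write, for large $n$,
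\[
\gamma_n^s=(1-\eps_n)\gamma^s+\eps_n\gamma'_n,\qquad\gamma'_n\in\Gamma(D),\quad0<\eps_n\to0.
\]
Since $V$ is convex and bounded, $\limsup_nV(\gamma^s_n)\leq V(\gamma^s)$. Together with \eqref{eq:V_smoothing}, this gives $\limsup_n\sqrt{V(\gamma_n)}\leq\sqrt{V(\gamma)}+4e^\kappa\sqrt{ds}$. Letting $s\to0$ shows that $V$ is upper semicontinuous.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{AF08} L.~Ambrosio and A.~Figalli. On the regularity of the pressure field of Brenier's weak solutions to incompressible Euler equations. \emph{Calc. Var. Partial Differential Equations}, 31:497--509, 2008.

\bibitem{AF09} L.~Ambrosio and A.~Figalli. Geodesics in the space of measure-preserving maps and plans. \emph{Arch. Ration. Mech. Anal.}, 194:421--462, 2009.

\bibitem{AGS08} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, second edition, 2008.

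\bibitem{AGS14} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. Metric measure spaces with Riemannian Ricci curvature bounded from below. \emph{Duke Math. J.}, 163:1405--1490, 2014.

\bibitem{ACLZ20} M.~Arnaudon, A.~B. Cruzeiro, C.~L\'eonard, and J.-C. Zambrini. An entropic interpolation problem for incompressible viscous fluids. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 56:2211--2235, 2020.

\bibitem{Arn66} V.~I. Arnold. Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits. \emph{Ann. Inst. Fourier}, 16:319--361, 1966.

\bibitem{Bar19} A.~Baradat. Continuous dependence of the pressure field with respect to endpoints for ideal incompressible fluids. \emph{Calc. Var. Partial Differential Equations}, 58, 2019.

\bibitem{BM20} A.~Baradat and L.~Monsaingeon. Small noise limit and convexity for generalized incompressible flows, Schr\"odinger problems, and optimal transport. \emph{Arch. Ration. Mech. Anal.}, 235:1357--1403, 2020.

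\bibitem{BFS09} M.~Bernot, A.~Figalli, and F.~Santambrogio. Generalized solutions for the Euler equations in one and two dimensions. \emph{J. Math. Pures Appl.}, 91:137--155, 2009.

\bibitem{Bre89} Y.~Brenier. The least action principle and the related concept of generalized flows for incompressible perfect fluids. \emph{J. Amer. Math. Soc.}, 2:225--255, 1989.

\bibitem{Bre91} Y.~Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.}, 44:375--417, 1991.

\bibitem{Bre93} Y.~Brenier. The dual least action problem for an ideal, incompressible fluid. \emph{Arch. Ration. Mech. Anal.}, 122:323--351, 1993.

\bibitem{Bre97} Y.~Brenier. A homogenized model for vortex sheets. \emph{Arch. Ration. Mech. Anal.}, 138:319--353, 1997.

\bibitem{Bre99} Y.~Brenier. Minimal geodesics on groups of volume-preserving maps and generalized solutions of the Euler equations. \emph{Comm. Pure Appl. Math.}, 52:411--452, 1999.

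\bibitem{BG03} Y.~Brenier and W.~Gangbo. $L^p$ approximation of maps by diffeomorphisms. \emph{Calc. Var. Partial Differential Equations}, 16:147--164, 2003.

\bibitem{CP26} L.-P. Chaintron and M.~Picco. A Dacorogna--Moser construction of transport maps on $\R^d$ with application to geodesics on the space of couplings. arXiv:2607.23241, 2026.

\bibitem{DL89} R.~J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98:511--547, 1989.

\bibitem{EM70} D.~G. Ebin and J.~Marsden. Groups of diffeomorphisms and the motion of an incompressible fluid. \emph{Ann. of Math.}, 92:102--163, 1970.

\bibitem{Eke78} I.~Ekeland. The Hopf--Rinow theorem in infinite dimension. \emph{J. Differential Geom.}, 13:287--301, 1978.

\bibitem{Erb10} M.~Erbar. The heat equation on manifolds as a gradient flow in the Wasserstein space. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 46:1--23, 2010.

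\bibitem{EKS15} M.~Erbar, K.~Kuwada, and K.-T. Sturm. On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces. \emph{Invent. Math.}, 201:993--1071, 2015.

\bibitem{Kec95} A.~S. Kechris. \emph{Classical descriptive set theory}. Springer, 1995.

\bibitem{Lav17} H.~Lavenant. Time-convexity of the entropy in the multiphasic formulation of the incompressible Euler equation. \emph{Calc. Var. Partial Differential Equations}, 56, 2017.

\bibitem{LMTV21} H.~Lavenant, L.~Monsaingeon, L.~Tamanini, and D.~Vorotnikov. Convex functions defined on metric spaces are pulled back to subharmonic ones by harmonic maps. arXiv preprint, July 2021.

\bibitem{Lis07} S.~Lisini. Characterization of absolutely continuous curves in Wasserstein spaces. \emph{Calc. Var. Partial Differential Equations}, 28:85--120, 2007.

\bibitem{MTV23} L.~Monsaingeon, L.~Tamanini, and D.~Vorotnikov. The dynamical Schr\"odinger problem in abstract metric spaces. \emph{Adv. Math.}, 426, 2023.

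\bibitem{OPS19} C.~Orrieri, A.~Porretta, and G.~Savar\'e. A variational approach to the mean field planning problem. \emph{J. Funct. Anal.}, 277:1868--1957, 2019.

\bibitem{RS14} T.~Rajala and K.-T. Sturm. Non-branching geodesics and optimal maps in strong $CD(K,\infty)$-spaces. \emph{Calc. Var. Partial Differential Equations}, 50:831--846, 2014.

\bibitem{Shn85} A.~I. Shnirelman. The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid. \emph{Mat. Sb. (N.S.)}, 128(170):82--109, 1985.

\end{thebibliography}}

\end{document}
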